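# Coloring Circular Arcs and Packing Two-Dimensional Vectors within a Factor of 7/6 + ε

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how well a circular-arc graph can be colored in polynomial time. The best published ratios known to us are $3/2$, which dates from 1980, and $1+1/e+o(1)$, which needs randomization and a superlogarithmic chromatic number. For every $\varepsilon>0$ we give a deterministic algorithm with ratio $7/6+\varepsilon$ on all instances. Color classes that have slack are handled by a linear program, and the other classes are found by local search.

The local search uses no geometry, and it yields a second result. We obtain a deterministic asymptotic $(7/6+\varepsilon)$-approximation for two-dimensional vector bin packing. This improves the ratio $4/3+\varepsilon$ of Kulik, Mnich and Shachnai.

## 1. Introduction

A proper coloring of a graph gives different colors to adjacent vertices, and the chromatic number $\chi$ is the least number of colors in such a coloring. Since $\chi$ is very hard to approximate in general, much of the work on coloring concerns graphs with a geometric model. The simplest of these are interval graphs, which a left-to-right sweep colors optimally.

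We consider the next case, intersection graphs of arcs of a circle. Coloring them models periodic scheduling [12] and wavelength assignment in optical rings [5]. Garey, Johnson, Miller and Papadimitriou [9] proved that the problem is NP-hard, and that it is polynomial for a fixed number of colors.

Approximation algorithms go back to Tucker [19], who conjectured that $3/2$ times the clique number is always enough colors. Karapetyan [11] proved this, which gives ratio $3/2$. Valencia-Pabon [20] gave better bounds when many arcs are needed to cover the circle. Kumar [15] rounded a multicommodity flow at random and obtained ratio $1+1/e+o(1)\approx1.368$ for $n$ arcs with $\chi=\omega(\log n)$. Caragiannis and Kaklamanis [5] combined such rounding with the combinatorial algorithms. To our knowledge, the published literature leaves open whether $3/2$ can be beaten on all instances, and whether $1+1/e$ can be beaten on all instances with large $\chi$. We answer both questions with a deterministic $(7/6+\varepsilon)$-approximation (Theorem 5.1).

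Our starting point is an idea of Bosek and Zych-Pawlewicz [4]. After the circle is cut open, the only difficulty is to make the colors at the two ends agree. They show for unit arcs that enough *slack*, meaning places where a color is idle, lets one permute the colors until the ends agree. A general instance may have no slack, but slack can be bought: a color class that gives up one arc becomes idle along it. For a class with $j$ suitable arcs, this costs a factor $j/(j-1)$, which is at most $7/6$ when $j\ge7$. The remaining classes are essentially sets of at most six arcs. We search for them by local improvements, with prices supplied by the linear program that handles the classes with slack.

The same distinction appears in two-dimensional vector packing, where a bin gains slack by giving up one large item. This problem has no asymptotic approximation scheme unless P = NP [23, 18]. Its asymptotic ratio went from $2+\varepsilon$ [8] to about $1.693$ [2], then to about $1.405$ [3], and then to $4/3+\varepsilon$ [14], the best published bound we know. We obtain $7/6+\varepsilon$ (Theorem 6.1). We do not determine the optimal ratio for either problem, and the exponents in our running times depend heavily on $\varepsilon$.

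Several tools come from earlier work. Bounded-size swaps for set packing were analyzed by Hurkens and Schrijver [10] and, with weights, by Arkin and Hassin [1]. Searching over large sets while optimizing the remainder exactly is the semi-local method of Duh and Fürer [7]. Our analysis uses the max-product recursion on a computation tree, as in [21]. Rounding bins that have slack in one coordinate follows [3] and uses the linear grouping of [8]. The main new ingredients are Theorems 4.1 and 4.2.

We proceed through three auxiliary problems, stated at the end of Section 2. Section 3 solves Slack Color Completion. Section 4 treats the Swap game and applies it to Tight Packing. Section 5 combines these results to color circular arcs, and Section 6 deals with vectors.

## 2. Preliminaries

Arcs are closed, and no arc is the whole circle. We identify a multiset $\mathcal A$ of arcs with its intersection graph. If only the graph is given, a model can be computed in linear time [16]. The number of arcs containing a point $u$ is $\operatorname{load}(\mathcal A,u)$. Its maximum, $\operatorname{load}(\mathcal A)$, is attained at an endpoint and is at most $\chi(\mathcal A)$.

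A *packing* is a family of pairwise disjoint nonempty sets. A function applied to a set or a family denotes the sum of its values. We write $\mathcal O_q(1)$ for a quantity bounded by a function of $q$ alone.

**Claim 2.1** ([9]). *For every fixed $k$, a proper $k$-coloring of a multiset of arcs can be found in polynomial time whenever one exists.*

**Observation 2.2.** *If all arcs of $\mathcal A$ miss a common point, then $\mathcal A$ can be colored with $\operatorname{load}(\mathcal A)$ colors in polynomial time.*

*Proof.* Cut the circle at that point and color the intervals greedily in the order of their left ends. ∎

The next observation is a special case of de Werra's balanced colorings [22].

**Observation 2.3.** *If all arcs of $\mathcal A$ miss a common point, then for every $N\ge1$ we can split $\mathcal A$ in polynomial time into $N$ parts, each with load at most $\lceil \operatorname{load}(\mathcal A,u)/N\rceil$ at every point $u$.*

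*Proof.* Put $\ell_u=\operatorname{load}(\mathcal A,u)$. The incidence matrix of points and intervals is totally unimodular. Taking every arc with weight $1/N$ gives load $\ell_u/N$. Hence some subfamily has load between $\lfloor \ell_u/N\rfloor$ and $\lceil \ell_u/N\rceil$ everywhere, and linear programming finds one. The other arcs have load at most $\ell_u-\lfloor \ell_u/N\rfloor\le (N-1)\lceil \ell_u/N\rceil$. Split them into $N-1$ parts by induction. ∎

We can now state the auxiliary problems.

**Slack Color Completion problem.** We are given arcs $\mathcal A$ with $\operatorname{load}(\mathcal A)\le k$ and a set $C$ of $c$ points, called *checkpoints*. We are also given nonnegative numbers $x_{a,p}$ and $m_p$ such that, for all $a\in\mathcal A$, $p\in C$ and points $u$,

$$\sum_{p\in C}x_{a,p}=1,\qquad x_{a,p}=0\ \text{ if } p\in a,\qquad \sum_{a\ni u}x_{a,p}\le m_p. \tag{1}$$

This is a fractional plan with $m_p$ colors that are idle at $p$. The goal is a proper coloring with roughly $\sum_p m_p$ colors.

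**Swap game.** A finite set $X$ of items carries weights $y:X\to[0,1]$. A set $S\subseteq X$ is *admissible* if $1\le|S|\le6$ and $y(S\setminus\{a\})\le1$ for all $a\in S$. Its *gain* is
$$w(S)=y(S)-\tfrac76 .$$
There are two packings $\mathcal P$ and $\mathcal Q$ of admissible sets. For $\mathcal Q'\subseteq\mathcal Q$, let $N(\mathcal Q')$ be the family of sets of $\mathcal P$ that meet a set of $\mathcal Q'$. A *$t$-move* either drops one set from $\mathcal P$, or replaces $N(\mathcal Q')$ by $\mathcal Q'$ for some $\mathcal Q'$ with $|\mathcal Q'|\le t$. We want to compare $\mathcal P$ with $\mathcal Q$ when no move helps much.

**Tight Packing problem.** The items of $X$ are partitioned into $\tau$ nonempty *types*. For $Y\subseteq X$, the vector $\#Y\in\mathbb Z^\tau$ counts the items of each type in $Y$. We are given a family $\mathcal F$ of nonempty sets of at most six items, and a linear program

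$$\Lambda(z)=\min\{f^\top x:\ x\ge0,\ Ax\ge z,\ Bx\ge b\},\qquad z\in\mathbb R^\tau .$$

Its data are rational, $f$ and $A$ are nonnegative, and it is feasible for every $z$. Thus $\Lambda$ is finite, convex and nondecreasing, and $\Lambda(z)\ge\Lambda(0)$ for all $z$. We assume the *slack condition*:

$$\Lambda(z+\#Y)\le\Lambda(z)+1\quad\text{for all } z, \tag{2}$$

whenever $Y$ is a single item or a proper subset of a member of $\mathcal F$. For a packing $\mathcal P\subseteq\mathcal F$, put $z(\mathcal P)=\#(X\setminus\bigcup\mathcal P)$. The goal is to minimize $|\mathcal P|+\Lambda(z(\mathcal P))$.

## 3. Slack Color Completion problem

Colors that are idle at the same point can be permuted there at no cost. So once every arc is assigned to a checkpoint, nothing remains to be closed up around the circle. It suffices to round the assignment.

**Lemma 3.1.** *Given (1) and an integer $N\ge1$, we can color $\mathcal A$ with at most*
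$$\sum_{p\in C} m_p+\frac{ck}{N}+cN(N+1)^c$$
*colors. The time is polynomial for fixed $c$ and $N$.*

*Proof.* Round each $x_{a,p}$ up or down to a multiple $x'_{a,p}$ of $1/N$, keeping $\sum_p x'_{a,p}=1$. Zeros stay zeros, and $\sum_{a\ni u}x'_{a,p}\le m_p+k/N$.

Group the arcs by the vector $(x'_{a,p})_{p\in C}$. There are at most $(N+1)^c$ groups. All arcs of a group miss every checkpoint in the support of its vector, so Observation 2.3 splits the group into $N$ parts. Assign $Nx'_{a,p}$ of these parts to $p$, where $a$ is any arc of the group.

Let $\mathcal A_p$ consist of all arcs assigned to $p$. Rounding up the loads of the parts adds at most $N$ per group, so
$$\operatorname{load}(\mathcal A_p,u)\le\sum_{a\ni u}x'_{a,p}+N(N+1)^c\le m_p+\frac kN+N(N+1)^c .$$
No arc of $\mathcal A_p$ contains $p$. Color each $\mathcal A_p$ by Observation 2.2, using disjoint palettes. ∎

## 4. The Swap game

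For sets of size $r$, bounded-size swaps lose a factor of about $r/2$ without weights [10], and about $r-1$ with arbitrary weights [1]. We avoid the larger loss because our gains come from weights on items and our sets are admissible. It also matters that the search charges $7/6$ for a set whose true cost is $1$. The proof of the following theorem is in Appendix A.

**Theorem 4.1.** *Let $d\ge6$ be an integer and $t=25^d$. If no $t$-move increases $w(\mathcal P)$ by more than $1/d$, then*
$$y\Big(\bigcup\mathcal Q\Big)-\frac76|\mathcal Q|\ \le\ y\Big(\bigcup\mathcal P\Big)-|\mathcal P|+\frac{2|X|}{d}.$$

The constant $7/6$ in this inequality is best possible. Take a cubic graph of girth greater than $t$. The items are its half-edges together with one private item per edge, all of weight $1/2$. Let $\mathcal P$ consist of the triples at the vertices, and $\mathcal Q$ of the triples at the edges. No move helps, and the two sides are equal apart from the error term.

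We now apply the game to Tight Packing.

**Theorem 4.2.** *For every integer $d\ge6$ there are a constant $\mu$ and a polynomial-time algorithm that finds a packing $\mathcal P\subseteq\mathcal F$ such that, for every packing $\mathcal Q\subseteq\mathcal F$,*
$$|\mathcal P|+\Lambda(z(\mathcal P))\le\frac76|\mathcal Q|+\Lambda(z(\mathcal Q))+\frac{2|X|}{d}+\mu\tau .$$

*Proof.* Put $t=25^d$ and $\mu=d(42t)^2$. We replace $\Lambda$ by its Moreau envelope [17],
$$\widetilde\Lambda(z)=\min_{z'\in\mathbb R^\tau}\Big(\Lambda(z')+\frac{\|z-z'\|_2^2}{2\mu}\Big).$$
Finding the minimizer $z'$ is a convex quadratic program with rational data, and such programs can be solved exactly in polynomial time [13].

Let $y=(z-z')/\mu$. Optimality of $z'$ says that $y$ is a subgradient of $\Lambda$ at $z'$:
$$\Lambda(\zeta)\ge\Lambda(z')+y\cdot(\zeta-z')\qquad\text{for all }\zeta. \tag{3}$$
Using the same $z'$ as a candidate for $z+h$ gives
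$$\widetilde\Lambda(z+h)\le\widetilde\Lambda(z)+y\cdot h+\frac{\|h\|_2^2}{2\mu}. \tag{4}$$

Give every item the $y$-value of its type. Since $\Lambda$ is nondecreasing, (3) implies $y\ge0$. Taking $\zeta=z'+\#Y$ in (3) shows that $y(Y)\le1$ for all $Y$ as in (2). Hence the weights lie in $[0,1]$, and every member of $\mathcal F$ is admissible.

**The algorithm.** Start with $\mathcal P=\emptyset$. In each round, compute $y$ for $z=z(\mathcal P)$. Try all ways to drop one set, and all ways to insert at most $t$ disjoint members of $\mathcal F$ while deleting the sets they meet. If some move increases $w(\mathcal P)$ by more than $1/d$ under the current weights, make it and start a new round. Otherwise stop.

**Analysis.** Let $\Phi=\frac76|\mathcal P|+\widetilde\Lambda(z(\mathcal P))$. A move covers at most $6t$ items and uncovers at most $36t$. It therefore changes $z$ by a vector $h$ with $\|h\|_2^2/(2\mu)\le1/(2d)$. By (4), each move that we make lowers $\Phi$ by more than $1/d-1/(2d)$. Initially $\Phi\le\Lambda(0)+|X|$ by (2), and always $\Phi\ge\Lambda(0)$. So there are at most $2d|X|$ moves.

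Consider the final $\mathcal P$, with its $z$, $z'$ and $y$. Each coordinate of $z-z'$ lies in $[0,\mu]$, so (2) and monotonicity give $\Lambda(z)\le\Lambda(z')+\mu\tau$. By (3) and $y\cdot(z-z')\ge0$,
$$\Lambda(z')\le\Lambda(z(\mathcal Q))+y\cdot(z-z(\mathcal Q))=\Lambda(z(\mathcal Q))+y\Big(\bigcup\mathcal Q\Big)-y\Big(\bigcup\mathcal P\Big).$$
Add $|\mathcal P|$ to both sides and apply Theorem 4.1. ∎

## 5. Circular-arc coloring problem

**Theorem 5.1.** *For every $\varepsilon>0$, there is a deterministic polynomial-time algorithm that colors any multiset $\mathcal A$ of arcs with at most $(7/6+\varepsilon)\chi(\mathcal A)$ colors.*

*Proof.* Fix an integer $q\ge6/\varepsilon$ with $q\ge2$. We show how to use at most $(7/6+5/q)\chi+\mathcal O_q(1)$ colors. This proves the theorem when $\chi$ exceeds a constant depending on $q$, and Claim 2.1 handles smaller $\chi$.

**The algorithm.** We run the following steps for every integer $k$ with $\operatorname{load}(\mathcal A)\le k\le|\mathcal A|$ and every nonempty set $C$ of at most $7q$ endpoints. We return the best coloring found.

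Put $c=|C|$. An arc is *long* if it contains a checkpoint, and *short* otherwise. It is *full* if it contains all checkpoints. Let $X^*$ be the multiset of full arcs. The other long arcs are the items $X$, and $|X|\le ck$.

*Step 1: types.* List the endpoints of the items in circular order. Form a grid from $C$ and every $(\lfloor k/(cq)\rfloor+1)$-th listed endpoint, starting with the first. The grid has at most $c+2c^2q$ points. Each open gap between consecutive grid points contains at most $k/(cq)$ listed endpoints.

The *core* of an item is its sub-arc from its first grid point to its last. Items with equal cores form a type, so $\tau=\mathcal O_q(1)$. An item and its core contain the same checkpoints. If a point $u$ lies in an item but outside its core, then the item has an endpoint in the open gap containing $u$. Therefore

$$\text{every point lies in } a\setminus\operatorname{core}(a)\text{ for at most } k/(cq)\text{ items } a. \tag{5}$$

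*Step 2: the program.* A *piece* is a core or a short arc. A core $I$ has demand $z_I$, and a short arc has demand $1$. There are nonnegative variables $m_p$ for $p\in C$, and $x_{I,p}$ for pieces $I$ and checkpoints $p\notin I$. Let $\Lambda(z)$ be the minimum of $\sum_p m_p$ subject to
$$\sum_p x_{I,p}\ge\operatorname{demand}(I)\ \text{ for all } I,\qquad \sum_{I\ni u}x_{I,p}\le m_p\ \text{ for all } p \text{ and } u .$$
It is enough to impose the second condition at endpoints $u$.

Let $\mathcal F$ consist of all nonempty sets of at most six pairwise disjoint items. We check (2). A single item misses a checkpoint, since it is not full. A proper subset of a member of $\mathcal F$ misses the checkpoints in any omitted arc. In both cases $Y$ consists of disjoint arcs that miss some $p$. Raising $m_p$, and $x_{\operatorname{core}(a),p}$ for each $a\in Y$, by $1$ covers the extra demand.

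*Step 3: coloring.* Find $\mathcal P$ by Theorem 4.2 with $d=7q^2$. Give one color to each full arc and one to each set of $\mathcal P$.

Take an optimal solution for $\Lambda(z(\mathcal P))$. For each uncolored arc $a$ with piece $I$, put $x_{a,p}=x_{I,p}/\sum_{p'}x_{I,p'}$. The denominator is at least the number of uncolored arcs with that piece. By (5), these numbers satisfy (1) with $m_p+k/(cq)$ in place of $m_p$. Color the remaining arcs by Lemma 3.1 with $N=cq$.

**Analysis.** Step 3 uses at most $|X^*|+|\mathcal P|+\Lambda(z(\mathcal P))+2k/q+\mathcal O_q(1)$ colors. Since $2|X|/d\le2k/q$, Theorem 4.2 bounds this by

$$|X^*|+\frac76|\mathcal Q|+\Lambda(z(\mathcal Q))+\frac{4k}{q}+\mathcal O_q(1) \tag{6}$$

for every packing $\mathcal Q\subseteq\mathcal F$.

Now let $k=\chi$ and fix an optimal coloring. Given $C$, call a color class *rich* if it has at least seven long arcs, and *poor* otherwise.

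**Claim 5.2.** *For one of the sets $C$ that we try, the short arcs of the poor classes have load at most $k/q$.*

*Proof.* Start with any one endpoint. While some endpoint lies in more than $k/q$ short arcs of poor classes, add it to $C$. These arcs belong to different classes, and they all become long. So the sum, over the classes, of $\min(7,\text{number of long arcs})$ grows by more than $k/q$. This sum never exceeds $7k$, so there are fewer than $7q$ additions. ∎

**Claim 5.3.** *For this $C$, some packing $\mathcal Q\subseteq\mathcal F$ satisfies*
$$|X^*|+\tfrac76|\mathcal Q|+\Lambda(z(\mathcal Q))\le\tfrac76k+k/q .$$

*Proof.* Each poor class that contains items contributes the set of its items to $\mathcal Q$. A full arc is the only long arc in its class. Hence $|X^*|+|\mathcal Q|$ is at most the number of poor classes.

We build a solution for $\Lambda(z(\mathcal Q))$. Assign all short arcs of poor classes to one checkpoint. By Claim 5.2, this costs at most $k/q$.

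Next consider a rich class $T$ with long arcs $a_1,\dots,a_j$, and choose checkpoints $p_i\in a_i$. For each $i$, the arcs of $T\setminus\{a_i\}$ are disjoint and miss $p_i$. Add $1/(j-1)$ to $m_{p_i}$, and to $x_{I,p_i}$ for the piece $I$ of each of these arcs. Every arc of $T$ is then covered to extent at least $1$. The cost is $j/(j-1)\le7/6$. ∎

Claim 5.3 and (6) give the bound $(7/6+5/q)\chi+\mathcal O_q(1)$, which completes the proof of Theorem 5.1. ∎

## 6. Set of two-dimensional vectors

We are given a multiset of vectors $a=(a_1,a_2)\in[0,1]^2$ with rational coordinates. They must be partitioned into as few bins as possible, so that the sum in each bin is at most $(1,1)$ coordinatewise. Let $k$ be the optimal number of bins.

**Theorem 6.1.** *For every $\varepsilon>0$, there is a deterministic polynomial-time algorithm that uses at most $(7/6+\varepsilon)k+\mathcal O_\varepsilon(1)$ bins.*

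*Proof.* Fix an integer $q\ge2$, and put
$$\delta=1/q^2,\qquad \gamma=\delta^2/2,\qquad \beta=\gamma\delta/(8q).$$
A vector is *large* if some coordinate is at least $\delta$, and *small* otherwise. It is *full* if both coordinates exceed $1-\delta$. Let $X^*$ be the multiset of full vectors, and let the other large vectors be the items $X$. A bin holds at most $2/\delta$ large vectors, so $|X|\le2k/\delta$.

**The algorithm.**

*Step 1: types.* Put $h=\lfloor\beta|X|\rfloor+1$ and sort the $2|X|$ coordinates of the items into one list. Form a grid in $[0,1]$ from the multiples of $\gamma$ and every $h$-th entry of the list. The grid has $\mathcal O_q(1)$ points, and each open gap contains fewer than $h$ entries.

The *core* of an item is obtained by rounding both coordinates down to the grid. Items with equal cores form a type. Since $\delta$ is a grid point, cores are large.

*Step 2: the program.* A *configuration* $K$ consists of a direction $i\in\{1,2\}$ and a multiset $M$ of cores such that
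$$\operatorname{room}(K)=(1,1)-\delta e_i-\sum_{I\in M}I\ \ge\ (0,0),$$
where $e_i$ is the $i$-th unit vector. A configuration has at most $2/\delta$ cores, so there are $\mathcal O_q(1)$ configurations.

Use nonnegative variables $x_K$, and $x_{a,K}$ for small vectors $a$. Let $\Lambda(z)$ be the minimum of $\sum_Kx_K$ subject to three conditions:

- every core $I$ is covered at least $z_I$ times, counting multiplicities;
- $\sum_Kx_{a,K}\ge1$ for every small $a$;
- $\sum_a x_{a,K}\,a\le x_K\operatorname{room}(K)$ for every $K$.

Let $\mathcal F$ consist of all nonempty sets of at most six items that fit in a bin. A single item is not full, so its core forms a configuration. A proper subset of a member of $\mathcal F$ omits an item with $a_i\ge\delta$ for some $i$, so its cores form a configuration of direction $i$. This proves (2).

Find $\mathcal P$ by Theorem 4.2 with $d=q^3$. Use one bin for each full vector and one for each set of $\mathcal P$.

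*Step 3: the remaining items.* Take an optimal solution for $\Lambda(z(\mathcal P))$, and open $\lfloor x_K\rfloor+1$ bins for each $K$. Let $m\le\Lambda(z(\mathcal P))+\mathcal O_q(1)$ be their number. Regard the cores in these bins as slots, and give every remaining item its own slot of its type.

Consider the items placed in bins of direction $i$, and let $i'$ be the other coordinate. Group them by $\lfloor a_i/\gamma\rfloor$, and sort each group by decreasing $a_{i'}$. Move the first $h$ items of each group to new bins of their own. Move every other item $a$ to the slot of the item $a'$ that is $h$ places earlier.

We have $a_{i'}\le\operatorname{core}(a')_{i'}$, since otherwise $h+1$ entries of the list would lie in one open gap. We also have $a_i\le\operatorname{core}(a')_i+\gamma$. So the items in a bin exceed its cores by at most $(2/\delta)\gamma=\delta$ in coordinate $i$, and not at all in coordinate $i'$. A bin of configuration $K$ therefore still has free space at least $\operatorname{room}(K)$. The number of new bins is at most $2(1/\gamma+1)h\le k/q+\mathcal O_q(1)$.

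*Step 4: small vectors.* Decrease the variables $x_{a,K}$ until $\sum_Kx_{a,K}=1$, and spread each of them evenly over the bins of $K$. This is a fractional assignment of the small vectors to the $m$ bins. The polytope of such assignments has one equation per vector and two capacity constraints per bin. Compute a vertex of it. At most $2m$ vectors are split at a vertex. Pack these into at most $2\delta m+1$ new bins, $1/\delta$ per bin, and pack the others as assigned.

**Analysis.** The algorithm uses at most

$$(1+2\delta)\big(|X^*|+|\mathcal P|+\Lambda(z(\mathcal P))\big)+k/q+\mathcal O_q(1) \tag{7}$$

bins. We construct a packing $\mathcal Q$ and a solution for $\Lambda(z(\mathcal Q))$ from an optimal solution. Consider one of its bins, and let $s$ be the sum of the small vectors in it. An empty configuration has room at least $(1/2,1/2)$.

1. *The bin has $j\ge7$ large vectors.* Omitting any one of them gives a configuration with room at least $s$. Take these $j$ configurations with weight $1/(j-1)$ each, and assign the small vectors to each with the same weight. The cost is $j/(j-1)\le7/6$.

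2. *The bin has at most six large vectors, and $s\le(1/q,1/q)$.* Add the set of its items to $\mathcal Q$, if that set is nonempty. Assign its small vectors to an empty configuration of weight $2/q$. Every bin with a full vector belongs to this case and contains no item.

3. *The bin has at most six large vectors, and $s_i>1/q$ for some $i$.* Removing a $1/q$ fraction of each small vector frees at least $\delta$ in coordinate $i$. The rest is covered by one configuration of direction $i$, with weight $1$. The removed fractions go to an empty configuration of weight $2/q$.

It follows that $|X^*|+\frac76|\mathcal Q|+\Lambda(z(\mathcal Q))\le(7/6+2/q)k$. Also $2|X|/d\le4k/q$. By Theorem 4.2, the bound (7) is at most
$$(1+2/q^2)(7/6+6/q)k+k/q+\mathcal O_q(1).$$
Taking $q$ large enough proves the theorem. ∎

The example after Theorem 4.1 shows that bounded-size moves cannot go below $7/6$ in the Swap game. For unweighted set packing, moves of logarithmic size do better than bounded ones [6]. We do not know whether they can be combined with the program $\Lambda$.

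## Appendix A. The Swap game – proof

*Proof of Theorem 4.1.* We first simplify the position. Dropping a set does not help by more than $1/d$, so $w(S)\ge-1/6$ for all $S\in\mathcal P$. Moreover,
$$y\Big(\bigcup\mathcal P\Big)-|\mathcal P|=\sum_{S\in\mathcal P}\big(w(S)+\tfrac16\big).$$
Deleting the sets of negative gain from $\mathcal P$ does not increase this sum, and does not make any replacement more profitable. So we assume that $w(S)\ge0$ on $\mathcal P$.

Put $v(T)=w(T)-1/d$ for $T\in\mathcal Q$, and delete from $\mathcal Q$ all sets with $v(T)\le0$. The original value $w(\mathcal Q)$ exceeds the new $v(\mathcal Q)$ by at most $|X|/d$. We now have

$$v(\mathcal Q')\le w(N(\mathcal Q'))\qquad\text{for all }\mathcal Q'\subseteq\mathcal Q\text{ with }|\mathcal Q'|\le t, \tag{8}$$

and it remains to prove

$$v(\mathcal Q)\le w(\mathcal P)+\frac{|\mathcal P|}{6}+\frac{|X|}{d}. \tag{9}$$

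Call an item $a$ *shared* if it lies both in a set $T_a\in\mathcal Q$ and in a set $S_a\in\mathcal P$. Let $T^\circ$ be the set of shared items of $T\in\mathcal Q$. It is nonempty by (8).

Define $g^0_a=0$ for all items, and $g^l_a=0$ for all $l$ if $a$ is not shared. For a shared item $a$, put

$$g^{l+1}_a=\max\Big\{0,\ v(T_a)-\sum_{b\in T_a^\circ\setminus\{a\}}\Big(w(S_b)-\sum_{c\in S_b\setminus\{b\}}g^l_c\Big)\Big\}. \tag{10}$$

Informally, $g^l_a$ is what a search of depth $l$ could earn from $T_a$ if $S_a$ were removed for free. The right side of (10) is monotone in $g^l$, so $g^l\le g^{l+1}$ by induction.

**Claim A.1.** *For $S\in\mathcal P$ and $l\le d$, we have $\sum_{a\in S}g^l_a\le w(S)$.*

*Proof.* We unroll (10) into a tree whose nodes are labeled by sets and whose edges are labeled by shared items. The root is a $\mathcal P$-node with label $S$ and level $l$.

Consider a $\mathcal P$-node with label $S'$ and level $i$. For each $c\in S'$ with $g^i_c>0$, other than the label of the parent edge, attach a $\mathcal Q$-node labeled $T_c$ by an edge labeled $c$. To this node attach, for each $b\in T_c^\circ\setminus\{c\}$, a $\mathcal P$-node of level $i-1$ labeled $S_b$, by an edge labeled $b$.

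The construction stops at level $0$ and creates at most $6(1+25+\dots+25^{l-1})\le t$ $\mathcal Q$-nodes. Let $n_T$ and $n_{S'}$ count the $\mathcal Q$-nodes labeled $T$ and the $\mathcal P$-nodes labeled $S'$. By (10) and induction from the leaves,

$$\sum_{a\in S}g^l_a-w(S)=\sum_{T\in\mathcal Q}n_Tv(T)-\sum_{S'\in\mathcal P}n_{S'}w(S'). \tag{11}$$

Fix a shared item $a$. Every $\mathcal Q$-node labeled $T_a$ has exactly one edge labeled $a$, and it leads to a $\mathcal P$-node labeled $S_a$. Every $\mathcal P$-node has at most one such edge. Hence $n_{S_a}\ge n_{T_a}$.

For $i\ge1$, put $\mathcal Q_i=\{T:n_T\ge i\}$ and $\mathcal P_i=\{S':n_{S'}\ge i\}$. We have shown that $N(\mathcal Q_i)\subseteq\mathcal P_i$. The right side of (11) equals $\sum_i\big(v(\mathcal Q_i)-w(\mathcal P_i)\big)$. Every term is nonpositive, by (8) and because $w\ge0$ on $\mathcal P$. ∎

By Claim A.1, $\sum_ag^d_a\le w(\mathcal P)\le|X|$. So for some $l<d$, the nonnegative numbers $e_a=g^{l+1}_a-g^l_a$ have sum at most $|X|/d$. Fix this $l$, write $g=g^l$, and put
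$$\sigma_S=w(S)-\sum_{a\in S}g_a\ \ge 0\qquad\text{for } S\in\mathcal P .$$

Each set $S\in\mathcal P$ now pays each of its items $a$ the amount
$$\pi_a=\frac56\,g_a+\frac13\,\sigma_S+\frac16\Big(y(a)-\frac16\Big).$$
For any admissible set $R$ and any $a\in R$,
$$y(a)-\tfrac16\ \ge\ y(R)-1-\tfrac16\ =\ w(R). \tag{12}$$
In particular, all payments are nonnegative.

**Claim A.2.** *Every $S\in\mathcal P$ pays at most $w(S)+1/6$.*

*Proof.* Let $r=|S|$. Since $\sum_{a\in S}g_a=w(S)-\sigma_S$ and $y(S)=w(S)+7/6$,
$$\sum_{a\in S}\pi_a=w(S)+\frac{2r-5}{6}\,\sigma_S+\frac{7-r}{36}.$$
So we need $6(2r-5)\sigma_S\le r-1$. This is clear for $r\le2$.

Let $r\ge3$. Summing $y(S\setminus\{a\})\le1$ over $a\in S$ gives $y(S)\le r/(r-1)$. Hence
$$\sigma_S\le w(S)\le\frac{7-r}{6(r-1)}.$$
It therefore suffices that $(2r-5)(7-r)\le(r-1)^2$. The difference between the two sides is $3(r-3)(r-4)$, which is nonnegative for every integer $r$. ∎

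**Claim A.3.** *Every $T\in\mathcal Q$ satisfies $\sum_{a\in T^\circ}\pi_a\ge v(T)-\sum_{a\in T^\circ}e_a$.*

*Proof.* Let $u$ denote the right side. We may assume that $u>0$. Put
$$j=|T^\circ|,\qquad \Gamma=\sum_{a\in T^\circ}g_a,\qquad \Sigma=\sum_{a\in T^\circ}\sigma_{S_a}.$$
The inner bracket in (10) equals $\sigma_{S_b}+g_b$. Thus, for every $a\in T^\circ$,
$$v(T)\le e_a+\Gamma+\Sigma-\sigma_{S_a}.$$
Averaging over $a$ gives $u\le\Gamma+\frac{j-1}{j}\Sigma$.

By (12), $y(a)-1/6\ge w(T)\ge u$ for all $a\in T$. Hence
$$\sum_{a\in T^\circ}\pi_a\ \ge\ \frac56\,\Gamma+\frac13\,\Sigma+\frac j6\,u .$$
If $j=1$, then $\Gamma\ge u$ and we are done. If $j\ge2$, put $\kappa=\frac{j}{3(j-1)}\le\frac23$. Then
$$\frac56\,\Gamma+\frac13\,\Sigma\ \ge\ \kappa\Big(\Gamma+\frac{j-1}{j}\Sigma\Big)\ \ge\ \kappa u .$$
The claim follows, because
$$\kappa+\frac j6-1=\frac{(j-2)(j-3)}{6(j-1)}\ge0$$
for every integer $j\ge2$. ∎

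The sets $T^\circ$ are disjoint and the payments are nonnegative. Summing Claim A.3 over $\mathcal Q$ and Claim A.2 over $\mathcal P$ therefore gives (9). This proves Theorem 4.1. ∎
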